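\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Mb}{\overline{\mathcal{M}}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\KK}{\mathcal{K}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ee}{\mathsf{e}}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\ka}{\kappa}
\newcommand{\pa}{\partial}
\newcommand{\SL}{\mathrm{SL}_2(\Z)}
\newcommand{\ev}{\mathrm{ev}}
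\newcommand{\wt}{\mathrm{wt}}
\newcommand{\gl}{\mathrm{gl}}
\newcommand{\LD}{\langle\!\langle}
\newcommand{\RD}{\rangle\!\rangle}

\begin{document}
\title[Elliptic orbifolds and Chow-valued modular forms]{Elliptic fibrations over orbifolds and Chow-valued modular forms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Mirror symmetry predicts that the Gromov--Witten generating functions of a Calabi--Yau target are quasi-modular \cite{BCOV}. In dimension one the targets are the quotients $X_r=[E/\mu_r]$ of an elliptic curve, with $r=1,2,3,4,6$. For numerical invariants the prediction was proved in \cite{OkP} for $r=1$, in \cite{KS,MR} for $r=3,4,6$, and in \cite{SZ} for $r=2$. Milanov, Ruan and Shen lifted it from numbers to cycles.

\begin{theorem}[\cite{MRS}]\label{t:MRS}
For $r=3,4,6$, the generating functions of the Gromov--Witten cycles of $X_r$, with values in $H^*(\Mb_{g,n})$, are quasi-modular forms for a finite index subgroup of $\SL$.
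\end{theorem}

Oberdieck and Pixton \cite{OPi} proved the same for $r=1$, together with a holomorphic anomaly equation. They conjectured both statements for elliptic fibrations with a section and integral fibers over a smooth projective variety. They also asked whether the result for $E$ holds in the Chow ring, and they pointed out that $X_r$ is an elliptic fibration over an orbifold point. Oberdieck \cite{O} has since made Chow-valued conjectures for families of abelian varieties.

This leads to the following question. For which elliptic fibrations over orbifolds is Theorem \ref{t:MRS} true, and is it true modulo rational equivalence? We give a complete answer for Weierstrass fibrations over projective orbifolds. Modularity can fail, already for numerical invariants of genus zero. Whenever it holds for those, it holds in every genus and in the Chow groups.

Let $B$ be a connected smooth Deligne--Mumford stack over $\C$ with quasi-projective coarse space, and let $\LL$ be a line bundle on $B$. Let
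\[
p:X\to B,\qquad y^2=x^3+ax+b,\qquad a\in H^0(\LL^4),\quad b\in H^0(\LL^6),
\]
be a Weierstrass fibration whose total space is a smooth stack. Let $\sigma$ be the class of the zero section, and put $\ell=c_1(\LL)$ and $\theta=\sigma+\ell/2$. The orbifold $X_r$ is the case $B=B\mu_r$.

We write $A_*$ for Chow groups with complex coefficients and $IX$ for the rigidified inertia stack. A \emph{type} is a triple $(g,n,k)$, where $k$ is a curve class on $B$ and either $k\ne0$ or $2g-2+n>0$. Let $\pi$ be the stabilization map to $\Mb_{g,n}(B,k)$. We consider the series
\[
\La_{g,n,k}=\sum_{p_*\beta=k}q^{\theta\cdot\beta}\,(\pi,\ev)_*[\Mb_{g,n}(X,\beta)]^{\rm vir},\qquad q=e^{2\pi i\tau},
\]
whose coefficients lie in $A_*\big(\Mb_{g,n}(B,k)\times_{(IB)^n}(IX)^n\big)$. It determines the Gromov--Witten cycles with all insertions, algebraic or cohomological. Each factor $IX$ splits into parts of weight $0$, $1$ and $2$ (Section \ref{s:state}). The class $\one$ has weight $0$, the class $\theta$ has weight $2$, and their orthogonal complement has weight $1$. Let $\ee$ be the operator which sends $\theta$ to $\one$ and kills the other two parts.

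A \emph{weak quasi-modular form} is a polynomial in the Eisenstein series $E_2$ whose coefficients are modular forms, holomorphic on $\HH$ and meromorphic at the cusps. A \emph{Chow-valued} form is a finite sum of Chow classes multiplied by such forms. The relevant condition on $X$ is:
\begin{itemize}
\item[$(\star)$] If the fiber over a point of $B$ is singular, then every automorphism of that point acts on $\LL$ with order at most $5$.
\end{itemize}
Our main results are the next two theorems.

\begin{theorem}\label{t:main}
Suppose that $(\star)$ holds. Let $r\ge1$ be an integer such that $r\theta\cdot\beta\in\Z$ for all curve classes $\beta$; one can always take $r=120$.
\begin{enumerate}
\item The part of $\La_{g,n,k}$ with weights $w_1,\dots,w_n$ is a Chow-valued weak quasi-modular form of weight $2g-2+\sum w_i$ for $\Gamma(r)$.
\item The holomorphic anomaly equation holds:
\begin{align*}
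\frac{\pa}{\pa E_2}\La_{g,n,k}(\gamma)
={}&\frac1{12}\sum_i\psi_i\,\La_{g,n,k}(\dots,\ee\gamma_i,\dots)
-\frac1{24}\gl_*\La_{g-1,n+2,k}(\gamma,\one,\one)\\
&-\frac1{24}\sum\gl_*\big(\La_{g_1,n_1+1,k_1}(\gamma',\one)\,\La_{g_2,n_2+1,k_2}(\gamma'',\one)\big).
\end{align*}
The last sum is over ordered stable splittings, and the notation is that of Section \ref{s:2}.
\item If $\LL$ is nef, the poles at the cusps have order at most $\ell\cdot k/2$ in $q$. If all automorphisms act trivially on $\LL$, then $\eta(\tau)^{12\ell\cdot k}\La_{g,n,k}$ is weak quasi-modular for $\SL$.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{t:converse}
Suppose that the coarse space of $B$ is projective and that $(\star)$ fails. Then some numerical three-point function of $X$, in genus zero and in fiber classes, is not a sum of weak quasi-modular forms for any finite index subgroup of $\SL$.
\end{theorem}

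For example, the theory of the surface $y^2=x^3+t_0(t_1+t_0^5)$ over $\PP(1,5)$ is quasi-modular, while that of $y^2=x^3+t_0(t_1^5+t_0^{35})$ over $\PP(1,7)$ is not. The case $B=B\mu_r$ of Theorem \ref{t:main} strengthens Theorem \ref{t:MRS} as follows.

\begin{corollary}
Let $r=1,2,3,4,6$ and $\alpha\in A^*((IX_r)^n)$. The series
\[
\sum_d q^{d/r}\,\pi_*\big(\ev^*\alpha\cap[\Mb_{g,n}(X_r,d)]^{\rm vir}\big)
\]
is a holomorphic quasi-modular form for $\Gamma(r)$ with values in $A_*(\Mb_{g,n}(B\mu_r))$. Hence the same is true of its image in $A^*(\Mb_{g,n})$.
\end{corollary}

The case $r=1$ is the question of \cite{OPi}. When $B$ is a variety, Theorem \ref{t:main} gives the two conjectures of \cite{OPi} in Chow groups, except that we obtain the predicted order of the pole only for nef $\LL$. We do not treat fibrations without a section, or fibers of higher dimension.

The proof in \cite{MRS} uses Teleman's classification \cite{Te}, which needs semisimplicity. Instead, we realize $X$ as a fixed component of a torus action on a family $Y$ of Fano cubic hypersurfaces. The cycles of $Y$ are Laurent polynomials in the Novikov variable, and we solve the localization formula for those of $X$. Equivariant families with smooth total space were used in Gromov--Witten theory by Gu\'er\'e \cite{Gu}. The use of many equivariant parameters, specialized to roots of unity, comes from the work of Chang, Guo, Li and Li on the quintic \cite{CGLL,CGL}. The passage from localization to quantization is due to Givental \cite{G}; see also \cite{CGT}. Each twisted sector turns out to be governed by a Kaneko--Zagier equation \cite{KZ}, whose projective monodromy is a quotient of a triangle group $(2,3,m)$. This group is finite exactly when $m\le5$, which is the origin of $(\star)$.

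Section \ref{s:2} sets up the quantization formalism in Chow groups. In Section \ref{s:3} we construct $Y$ and apply localization. Section \ref{s:4} contains the genus zero computations. We prove Theorem \ref{t:main} in Section \ref{s:5} and Theorem \ref{t:converse} in Section \ref{s:6}.

\section{Chow-valued field theories and quantization}\label{s:2}

\subsection{State spaces}\label{s:state}
A \emph{sector} is a connected component $B_c$ of $IB$. Let $o=o(c)$ be the order of its automorphism. Let $\ka=\ka(c)\in[0,1)$ be the age of $\LL^{-1}$, and let $m=m(c)$ be the denominator of $\ka$. We fix a common multiple $\nu$ of the $o(c)$.

Let $Z$ be a smooth stack with a proper representable map $p$ to $B$, and let $Z_c\subset IZ$ be the part over $B_c$. The \emph{state space} $\bH_Z$ is the Chow motive of $IZ$ relative to $IB$, as in \cite{CH}. Thus an \emph{operator} $\bH_Z\to\bH_{Z'}$ is a class in $A_*(IZ\times_{IB}IZ')$, operators compose by refined intersection, and summands are given by idempotents. \emph{Vectors} are classes on $IZ$. They are paired by $(\gamma,\gamma')=p_*(\gamma\cdot{\rm inv}^*\gamma')$, and $*$ denotes the adjoint. The \emph{degree} of an operator is the amount by which it shifts codimension plus age.

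A \emph{theory} $\Om$ on $\bH_Z$ is a collection of $S_n$-invariant classes on
\[
\Mb_{g,n}(B,k)\times_{(IB)^n}(IZ)^n,
\]
one for each type with $n\ge1$. Operators act on each factor, so we write $\Om_{g,n,k}$ as a multilinear form. An operator $V$ can also be used to join two markings. We intersect with $V$, push forward to the fiber product over $IB$, multiply by $o(c)$, and push forward by the gluing map $\gl$. For $V=1$ this is the operation in the splitting axiom of \cite{AGV}.

Now let $Z=X$. If $\ka=0$, then $X_c\to B_c$ is a Weierstrass fibration, and
\[
(\one,\one)=(\theta,\theta)=0,\qquad(\one,\theta)=1.
\]
The vectors $\one$ and $\theta$ of these sectors span the summands of weights $0$ and $2$. Their orthogonal complement has weight $1$, and it contains all sectors with $\ka\neq0$. Let $\wt$ be the weight operator. In Theorem \ref{t:main}(2) the two extra markings are joined by $\ee$, so the node runs over the sectors with $\ka=0$.

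If $\ka\ne0$, then $X_c$ is the disjoint union of the zero section and an affine part. The affine part is $x^3+ax+b=0$ for $m=2$, it is $y^2=b$ for $m=3$, and it is $x=y=b=0$ for $m\ge4$. The relative tangent class is $\LL^{-1}$ on the zero section and $\LL^2+\LL^3-\LL^6$ on the affine part. Hence the two parts have the same age if $1/6<\ka<5/6$. If $0<\ka\le1/6$, the age of the affine part is larger by one. Under $(\star)$ we have $m\le6$, and the affine part is empty for $m=6$. In that situation $X_c$ is finite and flat over $B_c$, and its age is constant.

\subsection{Quantization}
For a series $L(z)$ of operators put $L^\dagger(z)=L^*(-z)$. We call a power series $L(z):\bH'\to\bH$ \emph{symplectic} if $L^\dagger=L^{-1}$. For a theory $\Om$ on $\bH$, define a theory $\Om|L$ on $\bH'$ as a sum over the stable graphs of maps to $B$, each weighted by $1/|{\rm Aut}|$. We place $\Om$ at the vertices, $L(\psi)$ at the legs, and
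\begin{equation}\label{e:edge}
\frac{1-L(\psi)L^*(\psi')}{\psi+\psi'}
\end{equation}
at the edges. Cotangent lines always refer to coarse curves. This is the action of \cite{G,Te} without translation. It satisfies
\begin{equation}\label{e:group}
(\Om|L_1)|L_2=\Om|(L_1L_2).
\end{equation}
Indeed, $\psi$-classes pull back to $\psi$-classes under gluing, and the edge terms satisfy $V_{12}=V_1+L_1V_2L_1^*$; compare \cite[\S2]{PPZ}.

\subsection{Genus zero identities}
Consider the Gromov--Witten theory of $Z$, possibly twisted by an inverse Euler class. We allow a \emph{background} $t(z)$ in the untwisted sector. This means that we add $j$ markings carrying $t(\psi)$, divide by $j!$, forget these markings, and sum over $j$. Let $\LD\ ,\ \RD$ be the genus zero two-point function in fiber classes, with values in $A^*(IB)$. Define operators $S$ and $W$ by
\[
(\gamma,S(z)\gamma')=(\gamma,\gamma')+\LD\gamma,\tfrac{\gamma'}{z-\psi}\RD,\qquad
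(\gamma,W(z,w)\gamma')=\LD\tfrac{\gamma}{z-\psi},\tfrac{\gamma'}{w-\psi}\RD.
\]
We use two standard facts \cite{G,CG,Ts}. First,
\begin{equation}\label{e:W}
(z+w)W(z,w)=S^*(z)S(w)-1,\qquad S^\dagger=S^{-1}.
\end{equation}
Second, after pushing forward by $\pi$, a descendant insertion $G(\psi_i)$ becomes the insertion $[SG]_+(\psi_i)$, with $\psi_i$ now taken on $\Mb_{g,n}(B,k)$. Here $[\ ]_+$ is the regular part at $z=0$.

The proofs of these facts use only the splitting and forgetful axioms and linear equivalences between $\psi$-classes and boundary divisors. For the second, the difference of the two $\psi$-classes is the divisor where the $i$-th marking lies on a rational subcurve contracted by $\pi$. So both facts hold for Chow correspondences. The same applies to the divisor, dilaton and WDVV equations.

\section{A family of Fano hypersurfaces}\label{s:3}

Condition $(\star)$ is not used in this section or the next.

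\subsection{The construction}
Write $X$ as the plane cubic $x_2^2x_0=x_1^3+ax_1x_0^2+bx_0^3$, where the coordinates $x_0,x_1,x_2$ have classes $H-2\ell$, $H$, $H+\ell$. On $X$ we have
\[
H=3\theta+\ell/2,\qquad (H-2\ell)(H+\ell)=0.
\]
Let $N\geq5$ be a prime which does not divide $\nu$. Adding coordinates $w_1,\dots,w_N$ of class $H$ gives a $\PP^{N+2}$-bundle $P\to B$. Put
\[
Y=\Big\{x_2^2x_0=x_1^3+ax_1x_0^2+bx_0^3+\sum_i v_iw_i^3\Big\}\subset P\times\mathbb{A}^N.
\]
This stack is smooth. Where some $w_i\ne0$ we can solve for $v_i$, and where $w=0$ we use the smoothness of $X$.

Let $(\C^*)^N$ act so that $w_i$ has class $H+\lambda_i$ and $v_i$ has class $-3\lambda_i$. The fixed locus is
\[
F=X\sqcup B_1\sqcup\dots\sqcup B_N,
\]
where $B_i\cong B$ is the $w_i$-coordinate point over $v=0$. We specialize $\lambda_i=\zeta^i$, with $\zeta$ a primitive $N$-th root of unity. Every weight in the localization formula is a rational combination of at most three of the $\lambda_i$, so non-zero weights stay non-zero. Note that
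\begin{equation}\label{e:roots}
\prod_i(y+\lambda_i)=y^N+1,\qquad \prod_i(y-3\lambda_i)=y^N+\epsilon,\qquad\epsilon=-3^N.
\end{equation}

Let $\Om^Y$ be the equivariant theory of $Y$, with Novikov weights $Q^{H\cdot\beta}$. We view it as a theory on $\bH_F$: at each marking we apply the Gysin map to $IF$ and divide by the Euler class of its normal bundle in $IY$. The pairing on $\bH_F$ is divided by the same class. Finally, we multiply the genus $g$ classes by $\epsilon^{1-g}$ and the pairing by $\epsilon$. We take $N>\dim X$, so that this pairing restricts to the usual one on $\bH_X$.

\begin{lemma}\label{l:poly}
Each $\Om^Y_{g,n,k}$ is a Laurent polynomial in $Q^{1/\nu}$.
\end{lemma}
\begin{proof}
For fixed $k$ the degree $d=H\cdot\beta$ is bounded below. Since $c_1(T_{Y/B})=NH-\ell$, the virtual dimension tends to infinity with $d$. The map $(\pi,\ev)$ is proper and its target does not depend on $d$. So the push-forward vanishes for large $d$.
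\end{proof}

\subsection{Localization}
Let $S^Y$ and $W^Y$ be the operators of $Y$ with no background. Their coefficients are rational in $z$ and $w$, and we expand them at $0$. Let $\Om^F$, $S^F$ and $W^F$ refer to the theory of $F$ twisted by the inverse Euler class of $N_{F/Y}$, normalized as above, with the background
\begin{equation}\label{e:t}
t(z)=\big[z-zS^{Y*}(-z)\one\big]_+ .
\end{equation}

\begin{proposition}\label{p:loc}
The operator $L=S^F(S^Y)^{-1}$ is a symplectic power series in $z$, and $\Om^Y=\Om^F|L$.
\end{proposition}
\begin{proof}
We apply virtual localization \cite{GP}. Call a component of a fixed stable map \emph{moving} if it is not mapped into $F$. Such a component covers a line in a fiber and has special points only at the two ends, so $\pi$ contracts it. A \emph{vertex} is a maximal connected union of non-moving components which is not entirely contracted by $\pi$. The rest of the curve consists of rational trees in fibers. Each tree is a \emph{tail} (one attaching node), a \emph{leg} (one node and one marking), or an \emph{edge} (two nodes). The vertices, legs and edges form a stable graph of type $(g,n,k)$.

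Each tree ranges over the fixed loci of $\Mb_{0,1}(Y)$ or $\Mb_{0,2}(Y)$ whose attaching points lie on moving components. By the normalization sequence, the contribution of a fixed locus is the product of those of its vertices and trees, joined by $1/(-\psi-\psi')$ at each attaching node. The smoothing of a node of order $o$ has Euler class $(-\psi-\psi')/o$, which supplies the factor $o$ of Section \ref{s:state}.

At a marking on a moving component, $\psi$ has non-zero weight and $1/(z-\psi)$ is regular at $z=0$. At any other marking $\psi$ is nilpotent, and only negative powers of $z$ occur. Therefore the sum over tails gives \eqref{e:t}, by the string equation. Likewise the legs give $G_1(-\psi)$ and the edges give $G_2(-\psi,-\psi')$, where $G_1=[S^{Y*}]_+$ and $G_2$ is the part of $W^Y$ regular in both variables. We now push forward by $\pi$. The result is a graph sum with vertices $\Om^F$ and with leg and edge terms
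\[
L(z)=[S^F(z)G_1(-z)]_+,\qquad V(z,w)=[S^F(z)G_2(-z,-w)S^{F*}(w)]_{++}.
\]

To identify these, apply the same decomposition to $\Mb_{0,2}(Y)$. A marking with a descendant lies either on a moving component, or on a genus zero subcurve in $F$ carrying tails. For a power series $G$, expanding \eqref{e:W} in powers of $z/w$ gives
\[
G(z)+\mathop{\rm Res}_{w=0}W^F(z,w)G(-w)\,dw=S^{F*}(z)\cdot[S^F(w)G(-w)]_+\big|_{w=-z}.
\]
The two terms on the left correspond to the two cases. Using this at one marking and at both, we get
\[
S^{Y*}(z)=S^{F*}(z)L(-z),\qquad W^Y=W^F+S^{F*}(z)V(-z,-w)S^F(w).
\]
By \eqref{e:W}, the first equation says that $L=S^F(S^Y)^{-1}$. The second then says that $V$ is given by \eqref{e:edge}.
\end{proof}

\subsection{A cyclic symmetry}
Grade the operators on $\bH_F$ using ages in $Y$, and put $\deg z=1$. Degrees lie in $\frac1\nu\Z$, so they can be reduced modulo $N$. Let $\varsigma$ be the automorphism which permutes the $B_i$ cyclically and multiplies terms of degree $j$ by $\zeta^j$.

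\begin{lemma}\label{l:sym}
For a suitable direction of the cycle, $L$ and $L^\dagger$ are $\varsigma$-invariant. A $\varsigma$-invariant series of operators $\bH_X\to\bH_X$ has terms only in degrees divisible by $N$, where ages are now taken in $X$.
\end{lemma}
\begin{proof}
Before specialization, $L$ is homogeneous of degree $0$ if $\deg\lambda_i=1$ and $\deg Q=N$. It is also invariant under permuting the $\lambda_i$ and the $B_i$ together. At $\lambda_i=\zeta^i$, a cyclic permutation of the $\lambda_i$ is a rescaling by $\zeta$. This proves the claim for $L$, and hence for $L^\dagger=L^{-1}$. On $IX$, the ages in $X$ and in $Y$ differ by $N$ times the age of $\OO(H)$, which is zero modulo $N$.
\end{proof}

\section{Mirror symmetry and modular functions}\label{s:4}

\subsection{The mirror formula}
Put $\pa=Q\,d/dQ$. Let $h$ be quantum multiplication by $H$ on $Y$ in fiber classes, and let $\nabla=h-z\pa$. By Lemma \ref{l:poly}, $h$ is a polynomial in $Q^{1/\nu}$. The divisor equation gives
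\begin{equation}\label{e:qde}
\nabla\circ S^Y=S^Y\circ(H-z\pa).
\end{equation}

For a rational number $s$, put
\[
(y)_s=\prod_{b\le s}(y+bz)\Big/\prod_{b\le0}(y+bz),\qquad b\in s+\Z .
\]
Fix a sector $c$ and an integer $j>3\ka-1$, and define
\begin{equation}\label{e:I}
I(z)=\sum_d Q^d\,\frac{(3H)_{3d+j}}{(H-2\ell)_{d-2\ka}\,(H)_d\,(H+\ell)_{d+\ka}\prod_i(H+\lambda_i)_d}\,\one_d .
\end{equation}
The sum is over those $d$ for which one of $d-2\ka$, $d$, $d+\ka$ is a non-negative integer. The class $\one_d$ is the unit of the component of $P_c$ on which $\OO(H)$ has age $-d$ modulo $\Z$. The condition on $j$ makes every numerator a polynomial. We call classes restricted from $IP$ \emph{ambient}.

\begin{proposition}\label{p:mirror}
\begin{enumerate}
\item The vector $v=S^Y(z)I(-z)$ is a polynomial in $z$ and $Q^{\pm1/\nu}$. If $\ka=j=0$, then $v=\one$.
\item The operator $h-H$ is a sum of operators $\gamma\,(\gamma',\cdot)$ with $\gamma,\gamma'$ ambient.
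\end{enumerate}
\end{proposition}
\begin{proof}
A two-pointed genus zero map to a fiber of $P$, with monodromy $c$, is the quotient by $\mu_o$ of a map from a curve of genus zero. On this cover the pull-backs of $T_P$ and $\OO(3H)$ are globally generated. So the moduli stack for $P\times\mathbb A^N$ is smooth, and the spaces $H^0(C,f^*\OO(3H))$ form a vector bundle $\mathcal E$ on it. The virtual class for $Y$ is the localized top Chern class of $\mathcal E$ \cite{KKP}.

(1) The bundle $\mathcal E$ surjects onto the invariant part of the fiber of $\OO(3H)$ at the first marking. Hence on ambient vectors $S^{Y*}$ is the restriction of the operator for $P$ twisted by the Euler class of $\OO(3H)$. That operator is pulled back, via $\LL$, from the torus-equivariant theory of the toric stack $[\PP^{N+2}/\mu_o]$.

By the twisted mirror theorem \cite[\S4]{CCIT}, the extended twisted $I$-function of this stack lies on the Lagrangian cone of the twisted theory. When the extension variable is zero, this $I$-function is the untwisted series \eqref{e:I} with $j=0$. That series is $\one+O(z^{-2})$, so it is the $J$-function at the origin. The derivative in the extension variable is the series \eqref{e:I} for $c$ and $j$. It is tangent to the cone, which means that $v$ is a polynomial in $z$ in each degree $d$.

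At $z=\infty$, only finitely many terms of \eqref{e:I} contain non-negative powers of $z$. Each coefficient of $S^Y$ in $1/z$ is a polynomial in $Q^{1/\nu}$, as in Lemma \ref{l:poly}. This proves (1).

(2) Where the two markings have distinct images, $\mathcal E$ surjects onto the sum of the invariant fibers at both. Push forward the Euler class of the kernel. We get a class on an open subset of a product of projective bundles, hence a polynomial in the two hyperplane classes. So the two-point class of $Y$ is ambient away from the diagonal. The diagonal of a component $Y'$ of $IY$ occurs only for integers $d\geq 1$. The class then has dimension $\dim Y'+Nd-1>\dim Y'$, so the diagonal supports no correction.
\end{proof}

Let $I^X$ be the restriction to $X_c$ of \eqref{e:I}, with the factors $(H+\lambda_i)_d$ removed. It is homogeneous. By \eqref{e:roots}, it differs from $I|_X$ by terms whose degree is higher by at least $N$.

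\subsection{The Picard--Fuchs equation}
We recall the classical theory of level three; see \cite{BBG} and \cite[\S2]{SZ}. Define $u$, $Q$ and $I_0$ as functions of $\tau$ by
\[
u=\frac{\eta(\tau)^6}{\eta(\tau/3)^6},\qquad u^2=\frac{Q}{1-27Q},\qquad I_0=\sum_{d\ge0}\frac{(3d)!}{d!^3}Q^d .
\]
Then $Q$ is a Hauptmodul for $\Gamma^0(3)$. It takes the values $0$ and $1/27$ at the cusps, and it has triple poles on the set $\ZZ\subset\HH$ of elliptic points. It makes $\HH\setminus\ZZ$ a covering of $\Sigma=\C\setminus\{0,1/27\}$. The function $I_0$ is a modular form of weight one for $\Gamma^1(3)$, and it vanishes only on $\ZZ$. Moreover,
\begin{equation}\label{e:classical}
\pa\log q=\frac{3}{(1-27Q)I_0^2},\qquad E_4=(1-24Q)I_0^4 .
\end{equation}
Put $T=\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$ and $T'=\left(\begin{smallmatrix}1&0\\1&1\end{smallmatrix}\right)$. These generate $\SL$. The element $T'$ corresponds to a loop $\delta$ in $\Sigma$ which follows the interval $(0,1/27)$ and turns once around $1/27$.

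Let $\KK$ be the field of modular functions for all congruence subgroups. It is stable under $\pa$, and it contains $u^{1/6}$, $Q^{1/3}$ and $(1-27Q)^{1/3}$. Put $D=q\,d/dq$.

\begin{lemma}\label{l:KZ}
The substitution $f=u^\ka I_0\,\phi$ transforms the equation
\begin{equation}\label{e:HG}
(\pa+\ka)(\pa-2\ka)f=3Q(3\pa+1)(3\pa+2)f
\end{equation}
into
\begin{equation}\label{e:KZ}
D^2\phi=\tfrac14\ka^2E_4\,\phi .
\end{equation}
If $2\le m\le5$, all solutions of \eqref{e:HG} lie in $u^\ka\KK$. If $m=6$, the solutions in $Q^{-\ka}\C[[Q]]$ lie in $u^\ka\KK$.
\end{lemma}
\begin{proof}
The series $I_0$ solves \eqref{e:HG} for $\ka=0$, and $\pa\log u=\frac1{2(1-27Q)}$. Substituting, we get
\[
\pa^2\phi+\pa\log\big((1-27Q)I_0^2\big)\,\pa\phi=\frac{9\ka^2(1-24Q)}{4(1-27Q)^2}\,\phi .
\]
By \eqref{e:classical}, this is \eqref{e:KZ}.

The solutions of \eqref{e:KZ} are holomorphic on $\HH$, and $\SL$ acts on them in weight $-1$. Their exponents are $\pm\ka/2$, so $T^m$ acts by a sign. For $2\le m\le5$ the normal closure of $T^m$ is $\Gamma(m)$, because the modular curve has genus zero. So $\Gamma(m)$ acts either trivially, or by the character with value $-1$ on all conjugates of $T^m$. For odd $m$ this is the character of $\eta^{12}$. For even $m$ it sends $1+m\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)$ to $(-1)^{a+b+c}$. In all cases $\Gamma(2m)$ acts trivially, so $I_0\phi\in\KK$.

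For $\ka=1/6$ and $\ka=5/6$, the solutions in question are $\phi=\eta^{-2}$ and $\phi=E_4\eta^{-10}$.
\end{proof}

For $\ka=j=0$, write $Q^{H/z}I^X=I_0(\one+\mathbf t/z+\cdots)$. This series solves \eqref{e:HG} with $\ka$ replaced by $\ell/z$. By \eqref{e:KZ}, the class $\mathbf t-\ell\log u$ is affine in $\log q$. Comparing at $Q=0$ gives the mirror map
\begin{equation}\label{e:mirrormap}
\mathbf t=\theta\log q+\ell\log u .
\end{equation}

\subsection{The vertex over $X$}\label{s:vertex}
Fix a type $(g,n,k)$ with $n\ge1$. Only finitely many types occur at the vertices of its stable graphs; call them \emph{relevant}. For reasons of dimension, there is an $M\geq4$, independent of $N$, such that the graph sums of relevant types depend only on the operators modulo $z^M$. We write $\equiv$ for congruence modulo $z^M$.

Since $c_1(T_X)$ comes from $B$, the virtual dimensions for $X$ are bounded on each type. Choose $N$ larger than $M+\dim X+1$ and larger than these dimensions for all relevant types.

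Let $e_X$ be the projection $\bH_F\to\bH_X$, and put $L_X=e_XL$. Let $\Om^X$ and $S^X$ be the parts of $\Om^F$ and $S^F$ on $X$. Let $\bullet$ be the quantum product defined by $\La_{0,3,0}$.

\begin{lemma}\label{l:vertex}
For every relevant type $(g',n',k')$,
\[
\Om^X_{g',n',k'}=I_0^{-(2g'-2+n')}\,u^{\ell\cdot k'}\,\La_{g',n',k'} .
\]
The operator $S^X=1+S_1/z+\cdots$ is homogeneous of degree $0$, and
\begin{equation}\label{e:A}
L_X\circ\nabla=(A-z\pa)\circ L_X,\qquad A=H+\pa S_1=(\pa\log q)\,\theta\bullet{}+\ell\,\pa\log u .
\end{equation}
For $v$ as in Proposition \ref{p:mirror}, the vector $S^X(z)I^X(-z)$ has no negative powers of $z$, and it is $\equiv L_Xv$.
\end{lemma}
\begin{proof}
By \eqref{e:roots}, the normalized twisting class on $X$ is $1$ plus terms of codimension at least $N$. By \eqref{e:t} and Proposition \ref{p:mirror},
\[
t(z)|_X=(1-I_0)z+I_0(\mathbf t-H\log Q)+(\text{terms of degree}>N).
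\]
Each extra marking raises the virtual dimension by one. So the higher terms contribute nothing to the relevant types, or to $S^X$. The dilaton and divisor equations, with \eqref{e:mirrormap}, now give the formula for $\Om^X$. They also give the homogeneity of $S^X$ and the equation $z\pa S^X=AS^X-S^XH$. Together with \eqref{e:qde}, this gives \eqref{e:A}. Finally, $S^X(z)I^X(-z)$ is the part of lowest degree of the power series $L_Xv=S^X(z)I(-z)|_X$.
\end{proof}

\section{Monodromy and quasi-modularity}\label{s:5}

In this section we assume $(\star)$. Put $\RR=\C[Q^{\pm1/\nu},(1-27Q)^{-1}]$. We call a class or an operator \emph{algebraic} if each of its coefficients in $z$ is a finite sum of fixed Chow classes multiplied by elements of $\RR$. Algebraic objects continue analytically along all paths in $\Sigma$, and they are unchanged along $\delta$.

\subsection{Splitting off $X$}
Put
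\[
\Pi=L_X^\dagger L_X=S^Ye_X(S^Y)^{-1}=\sum_{i\ge0}\Pi_iz^i .
\]
Then $\Pi^2=\Pi=\Pi^\dagger$, and \eqref{e:qde} gives $z\pa\Pi=[h,\Pi]$.

\begin{lemma}\label{l:Pi}
The projector $\Pi$ is algebraic, and $\Pi_0$ is the projector onto the summand where $h$ is nilpotent. There is an algebraic symplectic series $R(z)$ with $R\Pi_0=\Pi R$.
\end{lemma}
\begin{proof}
In the untwisted sector, \eqref{e:I} and \eqref{e:qde} give
\[
(\nabla-2\ell)(\nabla+\ell)(1+\nabla^N)\one=3Q(3\nabla-z)(3\nabla-2z)\one .
\]
Put $z=0$. By associativity, the resulting relation for $h$ holds on all of $\bH_F$. Since $\ell$ is nilpotent, so is $h^2(h^N+1-27Q)$. The two factors are coprime over $\RR$. Hence there is an idempotent in $\RR[h]$ such that $h$ is nilpotent on its image and has an algebraic inverse on its kernel. This idempotent commutes with $\Pi_0$, and both equal $e_X$ at $Q=0$. So they are equal.

We now use induction on $i$. The equation $[h,\Pi_i]=\pa\Pi_{i-1}$ determines the off-diagonal blocks of $\Pi_i$ with respect to $\Pi_0$, because ${\rm ad}\,h$ has an algebraic inverse on these blocks. The equation $\Pi^2=\Pi$ determines the diagonal blocks. So $\Pi$ is algebraic. For $R$ we use the formula of \cite[I, \S4.6]{Ka}:
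\[
R=\big(\Pi\Pi_0+(1-\Pi)(1-\Pi_0)\big)\big(1-(\Pi-\Pi_0)^2\big)^{-1/2}.\qedhere
\]
\end{proof}

Consider the symplectic operators
\[
K=1-\tfrac1{12}zE_2\,\ee,\qquad\Theta=K\,I_0^{1-\wt}
\]
on $\bH_X$. The first one appears in \cite{OPi}. Put $\La^{\rm mod}=\La|K$ and $C=\Theta^{-1}L_X$. Then $R^{-1}C^\dagger$ is a symplectic isomorphism from $\bH_X$ to the image of $\Pi_0$.

\begin{proposition}\label{p:formula}
Let $\Om^0$ be the restriction of $\Om^Y|R$ to the image of $\Pi_0$. Then $\Om^0$ is algebraic. On the part with weights $w_1,\dots,w_n$ we have
\begin{equation}\label{e:formula}
u^{\ell\cdot k}\,I_0^{-w}\,\La^{\rm mod}_{g,n,k}=\big(\Om^0\,|\,R^{-1}C^\dagger\big)_{g,n,k},\qquad w=2g-2+\sum w_i .
\end{equation}
\end{proposition}
\begin{proof}
The first claim follows from Lemmas \ref{l:poly} and \ref{l:Pi}. We have $\Om^Y|R=\Om^F|(LR)$ and $LR\,\Pi_0=e_XLR$. So the edge terms of $LR$ never join a vertex over $X$ to a vertex over some $B_i$. Since $n\ge1$, only vertices over $X$ contribute to $\Om^0$. Now $LC^\dagger=\Theta$, so by \eqref{e:group} the right side of \eqref{e:formula} is $\Om^X|\Theta$. Apply Lemma \ref{l:vertex}, and note that both $2g-2+n$ and $k$ are additive over the vertices.
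\end{proof}

\subsection{The monodromy of $C$}

\begin{proposition}\label{p:C}
The following statements hold modulo $z^M$.
\begin{enumerate}
\item On a sector with $\ka=0$, the operator $C$ is algebraic.
\item On a sector with $\ka\ne0$, it is a finite sum of fixed operators multiplied by functions in $u^\ka\KK[Q^{1/\nu}]$. It continues analytically along all paths in $\Sigma$. Continuation along $\delta$ takes $C$ to $\rho\,C$, where $\rho$ is an orthogonal operator independent of $z$ and $Q$.
\end{enumerate}
\end{proposition}
\begin{proof}
(1) The summand of weight $1$ is orthogonal to the ambient classes and is preserved by $H$. By Proposition \ref{p:mirror}(2), we have $h=H$ on it. So $S^Y=1$ there, by \eqref{e:qde}. On this summand $L=S^X$ is both a power series and $1+O(1/z)$, so it is the identity. As $L$ is symplectic, the weight $1$ component of $C$ is the constant projection.

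For the other components, take $j=0$ and $v=\one$. The vector $S^X(z)I^X(-z)$ has the degree of $\one$ and no negative powers of $z$, so it equals $I_0\one$. Its coefficient of $1/z$ shows that $A\one=\pa\mathbf t$. Thus
\[
L_X\one\equiv I_0\one,\qquad L_X\nabla\one\equiv I_0\,\pa\mathbf t-z(\pa I_0)\one .
\]
The function $s=(D\log I_0-E_2/12)/I_0^2$ is modular for $\Gamma^0(3)$ and holomorphic on $\HH\setminus\ZZ$, so $s\in\RR$. Using \eqref{e:classical} and \eqref{e:mirrormap}, we find
\[
C\one\equiv\one,\qquad C\nabla\one\equiv\frac{3\theta+(\ell/2-3zs)\one}{1-27Q}.
\]
Apply $C^\dagger$ and use $C^\dagger C=\Pi$. It follows that $C^\dagger\one$ and $C^\dagger\theta$ are algebraic modulo $z^M$. This proves (1).

(2) Here $C=L_X$, and $F_c$ is finite and flat over $B_c$. So operators are graded by non-negative codimension. Let a bar denote the part of codimension zero. This is a ring homomorphism to a finite-dimensional algebra, which acts faithfully on the functions on a general fiber of $F_c$. Put $L_0=\bar L_X(0)$.

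\emph{Step 1: reduction to $L_0$.} The series $L_XL_0^*$ is $\varsigma$-invariant, and the age is constant on $X_c$. By Lemma \ref{l:sym}, it is congruent to its part of degree zero, which is $L_0L_0^*=1$. Therefore
\[
L_0\Pi=(L_XL_0^*)^\dagger L_X\equiv L_X .
\]
Since $\Pi$ is algebraic, it is enough to prove the claims for $L_0$.

\emph{Step 2: analytic continuation.} The operator $A$ has degree $1$, so $\bar A=0$. Then \eqref{e:A} gives $z\pa\bar L_X=-\bar L_X\bar\Pi\bar h$. The coefficients of $z^0$ and $z^1$ give
\[
\bar\Pi_0\bar h=0,\qquad\pa L_0=-L_0\bar\Pi_1\bar h .
\]
The second equation is a linear differential equation with algebraic coefficients, which are regular at $Q^{1/\nu}=0$. Hence $L_0$ converges near $0$ and continues along all paths in $\Sigma$. Its continuation $L_0'$ along $\delta$ solves the same equation and satisfies $L_0'=L_0'\bar\Pi_0$. So $L_0'=\rho L_0$ with $\rho=L_0'L_0^*$. The differential equation forces $\pa\rho=0$, and $L_0L_0^*=1$ forces $\rho\rho^*=1$.

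\emph{Step 3: the entries.} Among the functions on a general fiber of $X_c$, the ambient ones are spanned by the $\one_d$. Their orthogonal complement is killed by $\bar h$, by Proposition \ref{p:mirror}(2). By Step 2, $L_0$ is the identity on this complement, and so is $\bar\Pi_0$. Hence the corresponding rows of $L_0$ are constant. The complement is non-zero only for $m=2,3$, and then $u^\ka\in\KK$.

For the ambient rows, use \eqref{e:I} on the inverse sector, where $\ka'=1-\ka$, with $j=2$. In codimension zero we have $H=\ell=0$ on $X$ and $\bar S^X=1$. Hence $\bar I^X=z^2\varphi$ for a vector $\varphi$ independent of $z$. By Lemma \ref{l:vertex},
\[
\overline{L_Xv}\equiv z^2\varphi,\qquad\overline{L_X\nabla v}\equiv-z^3\pa\varphi .
\]
Applying $L_X^\dagger$ shows that $L_0^*\varphi$ and $L_0^*\pa\varphi$ are algebraic. We read off $\varphi$ from \eqref{e:I}.
\begin{itemize}
\item For $m=2,4,5$, the ambient space has dimension two, with the units of the zero section and of the affine part as a basis. The coordinates of $\varphi$ are $(3\pa+1)(3\pa+2)f$, where $f$ is a non-zero solution of \eqref{e:HG} for $\ka'$, with exponent $-\ka'$ or $2\ka'$ respectively. Their leading exponents differ, so $\varphi$ and $\pa\varphi$ are independent.
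\item For $m=6$, the dimension is one, and only the first of these coordinates occurs.
\item For $m=3$, the dimension is one, and $\varphi$ is a non-zero multiple of $Q^{2\ka'}(1-27Q)^{-2-\ka'}$.
\end{itemize}
In each case the coordinates lie in $u^{\ka'}\KK$; for the first two this is Lemma \ref{l:KZ}. Solving the linear system, we find that the ambient rows of $L_0$ lie in $u^{-\ka'}\KK[Q^{1/\nu}]=u^\ka\KK[Q^{1/\nu}]$.
\end{proof}

\subsection{Proof of Theorem \ref{t:main}}
First let $n\geq1$, and fix $w_1,\dots,w_n$. Apply all linear functionals on the Chow group to the corresponding part of $\La^{\rm mod}_{g,n,k}$, and let $\VV$ be the resulting space of scalar series. By Propositions \ref{p:formula} and \ref{p:C}, the space $\VV$ is finite-dimensional. Its elements converge for large ${\rm Im}\,\tau$ and continue along every path in $\HH\setminus\ZZ$.

\emph{Periodicity.} The number $\sigma\cdot\beta$ is determined modulo $\Z$ by the ages of $\OO(\sigma)$ at the markings. So $\tau\mapsto\tau+1$ multiplies $\La$ by a constant on each component of $(IX)^n$. The same holds for $\La^{\rm mod}$, because its edges lie in sectors with $\ka=0$. Thus $\VV$ is stable under $T$. It is fixed by $T^r$.

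\emph{Holomorphy on $\HH$.} By periodicity, the elements of $\VV$ also continue along every path in $\HH\setminus T\ZZ$. An elliptic element of order three fixes exactly one point of $\PP^1(\mathbb F_3)$. This point is $0$ for the stabilizer of a point of $\ZZ$, and it is $1$ for a point of $T\ZZ$. So $\ZZ\cap T\ZZ=\emptyset$. If $f\in\VV$ converges for ${\rm Im}\,\tau>y_0>0$, it therefore extends across every point of the line ${\rm Im}\,\tau=y_0$. Hence $f$ converges on all of $\HH$.

\emph{The action of $\SL$.} Continue \eqref{e:formula} along $\delta$. On the left, $u^{\ell\cdot k}$ is multiplied by $e^{\pm\pi i\ell\cdot k}$, and $\La^{\rm mod}$ is replaced by its transform under $T'$ in weight $w$. On the right, each leg is composed with the constant operator $\rho^*$, where $\rho=1$ if $\ka=0$. So $\VV$ is stable under $T'$, and hence under $\SL$, acting in weight $w$. In particular, the expansion of $f\in\VV$ at any cusp again belongs to $\VV$, so $f$ is meromorphic there.

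\emph{The level.} Suppose that the legs lie in sectors with parameters $\ka_1,\dots,\ka_n$. By Proposition \ref{p:C}, the $i$-th leg in \eqref{e:formula} contributes a function in $u^{-\ka_i}\KK[Q^{1/\nu}]$. An edge joins inverse sectors, so it contributes a function in $\KK[Q^{1/\nu}]$. On a twisted curve $\ell\cdot k+\sum\ka_i\in\Z$. Therefore $f/I_0^w\in\KK[Q^{1/\nu}]$ for all $f\in\VV$.

Write $f/I_0^w=\sum_{i=0}^{\nu-1}f_iQ^{i/(3\nu)}$ with $f_i\in\KK$. The left side is single-valued on $\HH$, and $Q$ has triple poles on $\ZZ$, so only $f_0$ occurs. Thus a congruence subgroup acts trivially on $\VV$. By Wohlfahrt's theorem \cite{W}, a congruence subgroup containing all conjugates of $T^r$ contains $\Gamma(r)$. So $\La^{\rm mod}$ is modular of weight $w$ for $\Gamma(r)$.

\emph{Conclusion.} The theory $\La^{\rm mod}$ does not depend on $N$, so its modularity holds for all types. By \eqref{e:group},
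\[
\La=\La^{\rm mod}\,\big|\,\exp\big(\tfrac1{12}zE_2\,\ee\big).
\]
The edge term of this graph sum is $-E_2\,\ee/12$. Counting weights gives (1), and differentiating in $E_2$ gives (2).

If $\LL$ is nef, then so is $\sigma+\ell$, and $\theta\cdot\beta\ge-\ell\cdot k/2$. This bounds the exponents of all elements of $\VV$, and so it bounds the poles at every cusp. If $\ka=0$ for all sectors, then $T$ and $T'$ both act on $\VV$ by $(-1)^{\ell\cdot k}$, as they do on $\eta^{12\ell\cdot k}$. This proves (3).

Finally, $\La_{g,1,k}(\one)$ is the pull-back of $\La_{g,0,k}$ to the universal curve, and its anomaly equation is the pull-back of the one claimed for $n=0$. This pull-back is injective, so the case $n=0$ follows.\qed

\section{Singular fibers with automorphisms of order at least six}\label{s:6}

We now prove Theorem \ref{t:converse}. Take an automorphism which violates $(\star)$, and replace it by a suitable power. We get a sector with $\ka=1/m$ and $m\ge6$, over which some fiber is singular. Let $\one'$ and $\one''$ be the units of the zero section and of the affine part of $X_c$. Let $\phi_\mp=q^{\mp\ka/2}(1+O(q))$ be the solutions of \eqref{e:KZ}, and put $f_\mp=u^\ka I_0\phi_\mp$. We regard them as functions of $\ka$ as well.

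\begin{lemma}
In this sector,
\begin{equation}\label{e:product}
\theta\bullet\one'=\xi\,\ell\,\one'+\phi_-^{-2}\,\one'',\qquad\xi=\frac{\pa}{\pa\ka}D\log\phi_- .
\end{equation}
\end{lemma}
\begin{proof}
We may take $j=0$ in \eqref{e:I}. We have $H=-\ell$ on the zero section and $H=2\ell$ on the affine part. Since $6\ka\le1$, this gives
\[
Q^{H/z}I^X=f_-(\ka+\ell/z)\,\one'+\frac{f_+(\ka+\ell/z)}{\ka z+\ell}\,\one''.
\]
The vector $S^X(z)I^X(-z)$ has no negative powers of $z$. It has the degree of $\one'$, which is smaller than that of $\one''$. So it equals $f_-\one'$, and $S^{X*}\one'=I^X/f_-$. Taking the coefficient of $1/z$, we get
\[
A\one'=\pa\Big(\frac{\pa\log f_-}{\pa\ka}\Big)\ell\,\one'+\frac1\ka\,\pa\Big(\frac{f_+}{f_-}\Big)\one''.
\]
Now use \eqref{e:A} and the Wronskian identity $D(\phi_+/\phi_-)=\ka\,\phi_-^{-2}$.
\end{proof}

\subsection{The case $m\ge7$}
Here $a=b=0$ on $B_c$, so the affine part is a copy of $B_c$. Pairing \eqref{e:product} with a point class shows that a non-zero multiple of $\chi=\phi_-^{-2}$ is a numerical three-point function.

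Suppose that $\chi$ is a sum of weak quasi-modular forms for a group $\Gamma$ of index $\mu$. Let $\chi_w$ be its component of highest weight, and let $\gamma=\left(\begin{smallmatrix}*&*\\c&d\end{smallmatrix}\right)\in\Gamma$ with $c\ne0$. Then $\chi(\gamma\tau)$ is a Laurent polynomial in $c\tau+d$ with periodic coefficients, and its top term is $(c\tau+d)^w\chi_w$. On the other hand, $\chi(\gamma\tau)=(c\tau+d)^2\phi^{-2}$ for some solution $\phi$ of \eqref{e:KZ}, and all solutions are periodic. So $\chi|_2\gamma=\chi_w$ for every such $\gamma$. It follows that $\chi$ is modular of weight $2$ for $\Gamma$.

The function $\chi$ has no zeros on $\HH$, and by assumption it has no poles there. So its norm to $\SL$ is a non-vanishing form of weight $2\mu$, which must have order $\mu/6$ at the cusp. But each of its $\mu$ factors $\phi^{-2}$ has order $\pm\ka<1/6$. This is a contradiction.

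\subsection{The case $m=6$}
Here $a=0$ on $B_c$, and $b$ vanishes at some point of $B_c$. At such a point $db\neq0$, because $X$ is smooth. Since $db$ is invariant, it is non-zero on the tangent space of $B_c$. So $6\ell$ is the class of a non-empty divisor on $B_c$. Pairing \eqref{e:product} with a power of an ample class shows that a non-zero multiple of $\xi$ is a numerical three-point function.

The function $y=D\log\phi_-$ satisfies $Dy+y^2=\ka^2E_4/4$. Differentiate in $\ka$ at $\ka=1/6$, where $y=-E_2/12$. We obtain
\begin{equation}\label{e:xi}
D\xi-\tfrac16E_2\,\xi=\tfrac1{12}E_4 .
\end{equation}
Suppose that \eqref{e:xi} has a solution which is a sum of weak quasi-modular forms. Then its component of weight $2$ is also a solution. If the leading term of this component in $E_2$ is $\xi_iE_2^i$, the coefficient of $E_2^{i+1}$ on the left is $-i\,\xi_i/12$. So $i=0$, and the solution is modular. By averaging, we may assume that it is modular for $\SL$. Comparing leading terms in $q$ shows that it is holomorphic at the cusp, with constant term $-1/2$. There is no such form of weight $2$. This completes the proof of Theorem \ref{t:converse}.\qed

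\end{document}
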